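\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\lra}{\longrightarrow}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\db}{\bar\partial}
\newcommand{\bs}{\bar\sigma}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
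\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[Formality and Higher Rozansky--Witten Classes]{Formality and the Vanishing of Higher Rozansky--Witten Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kapranov and Kontsevich extended the Rozansky--Witten classes of a holomorphic symplectic manifold from trivalent graphs to all of graph cohomology. We prove that on a compact hyperk\"ahler manifold all the additional classes vanish, also with tensor coefficients and with hyperholomorphic Wilson lines. The reason is that Kapranov's homotopy Lie algebra is formal inside the tensor DG category generated by the tangent bundle. The higher Rozansky--Witten terms in the period of a deformation quantization vanish as well, so that these periods form an explicit quadric.
\end{abstract}

\maketitle

\tableofcontents

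\section{Introduction}

Let $X$ be a compact K\"ahler manifold of dimension $2n$ with a holomorphic symplectic form $\sigma$. By Yau's theorem it carries a hyperk\"ahler metric \cite{Bea}. Rozansky and Witten \cite{RW} attached a class in $H^q(X,\cO_X)$ to every oriented trivalent graph with $q$ vertices, by placing the curvature at the vertices and contracting along the edges with $\sigma^{-1}$. These classes have become a basic tool in hyperk\"ahler geometry. They lie behind the formula of Hitchin and Sawon for the norm of the curvature \cite{HS} and the positivity of the Riemann--Roch polynomial \cite{Jia}.

Kapranov \cite{Kap} and Kontsevich \cite{Kon} showed that trivalent graphs account for only one part of a larger construction. We recall it in a form which also involves a holomorphic vector bundle $F$ of rank $r\geq 0$. Let $V=\C^{2n}$ be the standard symplectic space and put
$$\fn=\bigoplus_{w\geq 1}\fn_w,\qquad \fn_w=S^{w+2}V^*\oplus\big(S^wV^*\otimes\mathfrak{gl}_r\big).$$
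This is a graded Lie algebra, the semidirect product of Hamiltonian vector fields and matrix valued functions. We call $w$ the \emph{weight}. The group $G=\mathrm{Sp}(V)\times\mathrm{PGL}_r$ acts on $\fn$, the second factor being omitted if $r=0$. The tangent bundle $T$ and the bundle $F$ turn each finite-dimensional representation $U$ of $G$ into a vector bundle $\cU$. We write $\fg_w$ for the bundle obtained from $\fn_w$.

The covariant derivatives of the curvatures of $T$ and $F$ form a solution
$$\alpha=\sum_{w\geq1}\alpha_w,\qquad \alpha_w\in\Omega^{0,1}(\fg_w),$$
of the Maurer--Cartan equation. The class $a\in H^1(X,\fg_1)$ of its first term consists of the Atiyah classes of $T$ and $F$. Evaluating Lie algebra cochains on $\alpha$ gives the characteristic map
$$\chi:\big(H^q(\fn)_w\otimes U\big)^G\lra H^q(X,\cU),\qquad \chi(c)=\Big[\frac{1}{q!}\,c(\alpha,\dots,\alpha)\Big].$$
Here the subscript refers to cochains supported in total weight $w$, so $w\geq q$.

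A graph with $q$ vertices of valences $k_i\geq3$ defines an invariant cochain with $w-q=\sum(k_i-3)$. Graphs with legs correspond to non-trivial $U$, and graphs with Wilson lines to $r>0$. The classes of Rozansky and Witten are those with $w=q$. Graph cohomology is far from being concentrated in this degree \cite{KWZ}, and we call the classes $\chi(c)$ with $w>q$ \emph{higher Rozansky--Witten classes}. They are Massey products of the Atiyah class. The work on weight systems, for example \cite{RoWi}, has dealt with the trivalent case, and to our knowledge the following question left by \cite{Kap,Kon} has remained open.

\begin{question}\label{question}
Can the higher Rozansky--Witten classes of a compact hyperk\"ahler manifold be non-zero?
\end{question}

We answer it in every dimension and for every deformation type. Fix a hyperk\"ahler metric on $X$, with complex structures $I,J,K$, where $I$ is the given one, and let $\omega$ be the K\"ahler form of $I$. A Hermitian holomorphic bundle is \emph{hyperholomorphic} if its curvature $\beta$ satisfies $\beta(J\cdot,J\cdot)=\beta$. We call it \emph{projectively hyperholomorphic} if this holds for $\beta-\lambda\omega\cdot\mathrm{Id}$ with some constant $\lambda$.

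\begin{theorem}\label{thm_vanish}
Let $F$ be projectively hyperholomorphic, possibly zero. Then $\chi(c)=0$ for every $U$ and every $c\in(H^q(\fn)_w\otimes U)^G$ with $w>q$. Hence the image of $\chi$ consists exactly of the classes obtained from powers of the Atiyah class $a$ by $G$-equivariant contractions.
\end{theorem}

No stable range is assumed, so the theorem also covers the Gelfand--Fuks classes which do not come from graph cohomology.

The theorem is a consequence of formality. Let $\cA$ be the symmetric monoidal DG category whose objects are the finite-dimensional representations of $G$, and whose morphism complexes are the Dolbeault complexes of the bundles $\Hom(\cU,\cU')$. Let $\cH$ be its cohomology category, with zero differential. For $r=0$ the forms $\alpha_w$ are the brackets of Kapranov's $L_\infty$-structure on $T[-1]$, regarded as morphisms in $\cA$. For $r>0$ they include its action on $F$.

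\begin{theorem}\label{thm_formal}
Under the assumption of Theorem \ref{thm_vanish}, there are symmetric monoidal DG functors
$$\cA\hookleftarrow\cZ\xrightarrow{\ p\ }\cH$$
which are the identity on objects and quasi-isomorphisms on morphisms, such that all $\alpha_w$ lie in $\cZ$, and
$$p(\alpha_1)=a,\qquad p(\alpha_w)=0\quad\text{for } w\geq2.$$
\end{theorem}

The formality of Dolbeault algebras of hyperholomorphic bundles is known. It rests on Verbitsky's Hodge theory \cite{Ver}, and was established in various settings by Kaledin and Lehn \cite{KL}, Zhang \cite{Zha}, and Meazzini and Onorati \cite{MO}. The new assertion in Theorem \ref{thm_formal} is the one about $\alpha$. It also differs from Bandiera's theorem \cite{Ban} that Kapranov's brackets on the single complex $\Omega^{0,\bullet}(T)$ are homotopy abelian over $\C$. That theorem holds on every K\"ahler manifold, and forgets the tensor structure from which the graph classes are made.

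\begin{corollary}\label{cor_jets}
For every $k$, the cohomology of the jet bundle $J^k\cO_X$ is that of the complex $\bigoplus_{i\leq k}H^\bullet(X,S^i\Omega^1_X)$ whose differential is the action of the Atiyah class. The spectral sequences of the order filtrations on $J^k\cO_X$ and on the sheaf $\mathcal{D}_X^{\leq k}$ of differential operators degenerate at $E_2$.
\end{corollary}

Higher Rozansky--Witten terms also occur in deformation quantization. A quantization of $(X,\sigma)$, by which we mean a sheaf of algebras, has a period $\theta\in[\sigma]+\hbar H^2(X,\C)[[\hbar]]$. Nest and Tsygan \cite{NT} showed that the $(0,2)$-component of $\theta$ is determined by the other components through an infinite sequence of non-linear maps, which they related to the Rozansky--Witten construction; see also Bezrukavnikov and Kaledin \cite{BK}. We show that the trivalent graph with two vertices gives the only quantum correction.

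Suppose that $X$ is irreducible, with Beauville--Bogomolov form $q_X$. Define Fujiki constants by $\int_Xx^{2n}=C_0\,q_X(x)^n$ and $\int_Xc_2(X)x^{2n-2}=C_2\,q_X(x)^{n-1}$, and put
$$r_X=\frac{(2n-1)C_2}{24\,C_0}.$$
This is the constant in the extended Mukai vector of $\cO_X$ \cite{Bec}. With the usual integral normalization of $q_X$ it equals $(n+3)/4$ for $K3^{[n]}$-type and $(n+1)/4$ for generalized Kummer type.

\begin{theorem}\label{thm_period}
Let $X$ be irreducible. A series $\theta\in[\sigma]+\hbar H^2(X,\C)[[\hbar]]$ is the period of a deformation quantization of $(X,\sigma)$ if and only if
$$q_X\Big(\frac{\theta}{2\pi i\hbar}\Big)=-2r_X.$$
\end{theorem}

In section 2 we recall Verbitsky's lemma and construct the functor $p$. In section 3 we construct $\alpha$ and prove the key fact that its higher terms are exact for Verbitsky's second differential. Theorems \ref{thm_vanish} and \ref{thm_formal} and Corollary \ref{cor_jets} are proved in section 4, and Theorem \ref{thm_period} in section 5. Section 6 describes the situations which the argument does not reach.

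\section{Verbitsky's Lemma}

Write $T=T^{1,0}X$ and $E=T^*$. The letters $u,v,v_i$ will denote vectors of type $(1,0)$. The complex linear extension of $J$ maps $T^{1,0}X$ isomorphically onto $T^{0,1}X$, so every vector of type $(0,1)$ has the form $Ju$.

For a Hermitian holomorphic bundle $N$, let $A^q(N)=\Omega^{0,q}(N)$, and let $d^\nabla=\nabla'+\db$ be the exterior covariant derivative of the Chern connection. Define the parallel isomorphism $j:\Omega^{q,0}(N)\to A^q(N)$ by
$$(j\xi)(Ju_1,\dots,Ju_q)=\xi(u_1,\dots,u_q),$$
and put
$$\delta=j\circ\nabla'\circ j^{-1}:A^q(N)\lra A^{q+1}(N).$$
Thus $(\delta s)(Ju)=\nabla_us$ for a section $s$. The operator $\delta$ has square zero. It obeys the Leibniz rule for tensor products, commutes with parallel bundle maps, and kills parallel forms.

\begin{theorem}[{\cite[Section 4]{Ver}; see also \cite{MO}}]\label{thm_ver}
Let $N$ be a hyperholomorphic bundle on a compact hyperk\"ahler manifold. Then $\db\delta+\delta\db=0$ on $A^\bullet(N)$, and
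$$\Ker\db\cap\Ker\delta\cap(\Img\db+\Img\delta)=\Img\db\delta.$$
\end{theorem}

Verbitsky states this for $(q,0)$-forms, and conjugation by $j$ gives the version above. The operators $\db+\zeta\delta$ are the Dolbeault operators of $N$ along the twistor family. The theorem expresses, at the level of forms, that the $q$-th cohomology is pure of weight $q$ on the twistor line.

Put $Z(N)=\Ker\delta$ and $B(N)=\Img\delta$. The next lemma is the argument of \cite{DGMS}.

\begin{lemma}\label{lem_p}
Let $N$ be hyperholomorphic. There is a unique linear map $p:Z(N)\to H^\bullet(X,N)$ which kills $B(N)$ and sends each $\db$-closed form to its Dolbeault class. It is compatible with tensor products and parallel maps. Both arrows in
$$(A^\bullet(N),\db)\hookleftarrow(Z(N),\db)\xrightarrow{\ p\ }(H^\bullet(X,N),0)$$
are quasi-isomorphisms.
\end{lemma}

\begin{proof}
We use Theorem \ref{thm_ver} repeatedly. If $x\in Z(N)$, then $\db x=\db\delta f$ for some $f$. Hence $Z(N)=(Z(N)\cap\Ker\db)+B(N)$. A $\db$-closed element of $B(N)$ is $\db$-exact. So $p$ exists and is unique, and $p\db=0$. The product of a $\delta$-closed form and a $\delta$-exact form is $\delta$-exact, which gives the compatibility with products. The compatibility with parallel maps is clear.

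If $\db x=0$, then $\delta x=\delta\db f$ for some $f$, and $x-\db f\in Z(N)$ has the same class as $x$. If $x\in Z(N)$ is $\db$-exact, then $x=\db(\delta f)$ with $\delta f\in Z(N)$. Therefore the inclusion is a quasi-isomorphism. The map $p$ induces the same map on cohomology.
\end{proof}

The tangent bundle is hyperholomorphic, and $\sigma$ is parallel by Bochner's principle. If $F$ is projectively hyperholomorphic, the induced connection on each bundle $\cU$ has holonomy in a compact group and has $J$-invariant curvature. So Lemma \ref{lem_p} applies to every $\cU$.

\section{Kapranov's Tensors}

We construct $\alpha$ with Fedosov's calculus \cite{Fed}, in order to fix normalizations for section 5. Lemmas \ref{lem_taylor} and \ref{lem_mc} reformulate results of \cite{Kap}. A similar combination of the constructions of Kapranov and Fedosov is used for K\"ahler forms in \cite{CLL}.

Let $P=\prod_{k\geq0}S^kE$ be the bundle of formal functions on the fibers of $T$. Choose a local frame $e_a$ of $T$, with dual $(1,0)$-forms $e^a$ and fiber coordinates $y^a$. Write $\partial_a=\partial/\partial y^a$ and sum over repeated indices. If $\sigma=\frac12\sigma_{ab}e^a\wedge e^b$, the fiberwise Poisson bracket is
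$$\{f,g\}=\Pi^{ab}\,\partial_af\,\partial_bg,\qquad \Pi^{ab}\sigma_{bc}=\begin{cases}1&a=c,\\0&a\neq c.\end{cases}$$
We identify $f\in S^kE$ with the symmetric multilinear form $\partial_{v_1}\cdots\partial_{v_k}f$.

The Koszul operator $\kappa=e^a\wedge\partial_a$ anticommutes with $\nabla'$ and with $\db$, because the Levi-Civita connection has no torsion. Its curvature acts on $P$ as $\{\rho,\cdot\}$ for a unique $\rho\in\Omega^{1,1}(S^2E)$. This form is $J$-invariant, and the Bianchi identities say that $\kappa\rho=0$ and $d^\nabla\rho=0$.

For any Hermitian holomorphic bundle $N$, consider on $\Omega^{\bullet,\bullet}(P\otimes N)$ the operator
$$D=\nabla'-\kappa.$$
It is a derivation of all fiberwise products and brackets, and $D^2=0$ since all curvatures have type $(1,1)$. The operator $D\db+\db D$ is the curvature of $P\otimes N$.

\begin{lemma}\label{lem_taylor}
\begin{enumerate}[(i)]
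\item For every $x\in A^q(N)$ there is a unique $\tau(x)\in A^q(P\otimes N)$ with $D\tau(x)=0$ and $\tau(x)|_{y=0}=x$.
\item Let $\beta\in\Omega^{1,1}(S^mE\otimes N)$ satisfy $\kappa\beta=0$ and $\nabla'\beta=0$. Then there is a unique $t(\beta)\in A^1(P\otimes N)$ with $Dt(\beta)=-\beta$ and $t(\beta)|_{y=0}=0$. Its component $t_k$ of degree $k$ in $y$ vanishes for $k\leq m$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (ii) we must take $t_k=0$ for $k\leq m$ and solve
\begin{equation}\label{eq_rec}
\kappa t_{m+1}=\beta,\qquad \kappa t_{k+1}=\nabla't_k\quad(k>m).
\end{equation}
The right hand sides are $\kappa$-closed, since by induction $\kappa\nabla't_k=-\nabla'\kappa t_k=0$. Exactness of the Koszul complex gives a unique solution at each step. For (i) run the second recursion from $k=0$, starting with $x$.
\end{proof}

The component of degree $k$ of $\tau(x)$ is the $k$-th covariant derivative of $x$ in directions of type $(1,0)$, which is therefore symmetric. For a function $f$, the components of degree $k$ of $\tau(\delta f)$ and of $\delta\tau(f)$ are both given by the $(k+1)$-st such derivative of $f$. Hence
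\begin{equation}\label{eq_taudelta}
\tau(\delta f)=\delta\tau(f).
\end{equation}

Let $\beta_F$ be the curvature of $F$. Kapranov's tensors are the components of
$$R=t(\rho)=R_3+R_4+\cdots,\qquad L=t(\beta_F)=L_1+L_2+\cdots,$$
where $L$ is formed with $N=\End F$ and $m=0$. We put $\alpha_w=R_{w+2}+L_w$.

\begin{lemma}\label{lem_mc}
We have $\db\alpha+\frac12[\alpha,\alpha]=0$. The map $\tau$ identifies the infinite jet bundles of $\cO_X$ and $F$ with $P$ and $P\otimes F$, equipped with the Dolbeault operator $\db+\alpha$.
\end{lemma}

\begin{proof}
Put $\varrho=\rho+\beta_F$. Then $D\alpha=-\varrho$, $\db\varrho=0$ and $D\db+\db D=[\varrho,\cdot]$. It follows that
$$D\big(\db\alpha+\tfrac12[\alpha,\alpha]\big)=[\varrho,\alpha]+\db\varrho-[\varrho,\alpha]=0.$$
The form in parentheses vanishes at $y=0$, so it is zero by Lemma \ref{lem_taylor} (i).

The same identities show that $D$ anticommutes with $\db+\alpha$ on $P$ and on $P\otimes F$. The action of $\alpha$ produces no constant term, so $(\db+\alpha)\tau(s)=\tau(\db s)$ for every local section $s$. Thus the smooth isomorphism given by $\tau$ takes jets of holomorphic sections to holomorphic sections, and is holomorphic.
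\end{proof}

Since $D$ is a derivation, $\tau$ preserves products and Poisson brackets of holomorphic functions. It is therefore a smooth family of formal Darboux charts, and $\alpha$ is the Dolbeault operator of the bundle of such charts. This identifies our $\chi$ with the map defined by formal geometry in \cite{Kon}.

The following proposition is the key step. It rests on the total symmetry of the curvature of a hyperk\"ahler metric and of its derivatives in directions of type $(1,0)$.

\begin{proposition}\label{prop_key}
In Lemma \ref{lem_taylor} (ii), assume that $\beta(J\cdot,J\cdot)=\beta$. Then $\delta t_{m+1}=0$, and $t_k$ is $\delta$-exact for every $k\geq m+2$.
\end{proposition}

\begin{proof}
For $k\geq m+1$ define an $N$-valued multilinear form on $T$ by
$$\Phi_{k+1}(u,v_1,\dots,v_k)=t_k(Ju)(v_1,\dots,v_k).$$
It is symmetric in its last $k$ arguments. Since $J$ is parallel, equations \eqref{eq_rec} become
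\begin{align}
\Phi_{m+2}(u,v,v_1,\dots,v_m)&=\beta(v,Ju)(v_1,\dots,v_m),\label{eq_phi1}\\
\Phi_{k+2}(u,v,v_1,\dots,v_k)&=(\nabla_v\Phi_{k+1})(u,v_1,\dots,v_k).\label{eq_phi2}
\end{align}

We claim that all these forms are totally symmetric. The invariance of $\beta$ gives
$$\beta(v,Ju)=\beta(Jv,-u)=\beta(u,Jv).$$
So $\Phi_{m+2}$ is also symmetric in its first two arguments, which proves the claim for it. Suppose $\Phi_{k+1}$ is totally symmetric. By \eqref{eq_phi2}, the form $\Phi_{k+2}$ is symmetric in $u,v_1,\dots,v_k$. By definition it is symmetric in $v,v_1,\dots,v_k$. As $k\geq1$, these permutations generate the full symmetric group.

We may now regard $\Phi_{k+1}$ as a section of $S^{k+1}E\otimes N$. Exchanging $u$ and $v$ in \eqref{eq_phi2} gives
$$t_{k+1}(Ju)(v,v_1,\dots,v_k)=(\nabla_u\Phi_{k+1})(v,v_1,\dots,v_k).$$
This says that
$$t_{k+1}=\delta\Phi_{k+1}\qquad\text{for all }k\geq m+1.$$
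Finally, $j^{-1}t_{m+1}$ is the $(1,0)$-form $u\mapsto\Phi_{m+2}(u,\cdot)$. By \eqref{eq_phi2}, applying $\nabla'$ to it gives the antisymmetrization of $\Phi_{m+3}$ in its first two arguments, which is zero.
\end{proof}

\begin{corollary}\label{cor_alpha}
If $F$ is projectively hyperholomorphic, then $\alpha_1\in Z(\fg_1)$, and $\alpha_w\in B(\fg_w)$ for all $w\geq2$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop_key} to $\rho$ and to the $J$-invariant form $\beta_F-\lambda\omega\cdot\mathrm{Id}$. Since $\omega$ is parallel, $t(\omega)$ consists of a single parallel term of degree one in $y$, and this term is $\delta$-closed.
\end{proof}

\section{Case of Graph Classes}

\begin{proof}[Proof of Theorem \ref{thm_formal}]
Let the morphism complexes of $\cZ$ be $Z(\Hom(\cU,\cU'))$. Composition, tensor product and the symmetry are built from products of forms and parallel maps. So $\cZ$ is a symmetric monoidal DG subcategory of $\cA$, and Lemma \ref{lem_p} gives the two functors.

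By Corollary \ref{cor_alpha}, all $\alpha_w$ lie in $\cZ$ and $p(\alpha_w)=0$ for $w\geq2$. The component of weight one of the Maurer--Cartan equation is $\db\alpha_1=0$, so $p(\alpha_1)=a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_vanish}]
Since $G$ is reductive, we can represent $c$ by a $G$-equivariant cocycle $(\Lambda^q\fn)_w\to U$. It induces a parallel bundle map, so
$$c(\alpha,\dots,\alpha)=\sum_{w_1+\dots+w_q=w}c(\alpha_{w_1},\dots,\alpha_{w_q})$$
lies in $Z(\cU)$. This form is $\db$-closed, because $c$ is a cocycle and $\alpha$ satisfies the Maurer--Cartan equation. Its Dolbeault class is therefore its image under $p$, which is
$$\sum_{w_1+\dots+w_q=w}c\big(p(\alpha_{w_1}),\dots,p(\alpha_{w_q})\big).$$
If $w>q$, every summand has some $w_i\geq2$, and vanishes by Theorem \ref{thm_formal}.

If $w=q$, the class is $c(a,\dots,a)$. Every equivariant map $\Lambda^q\fn_1\to U$ is a cocycle, since $\Lambda^{q+1}\fn$ has no part of weight $q$. This describes the image of $\chi$.
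\end{proof}

Corollary \ref{cor_jets} is a special case of a statement about natural bundles. Let $M=\bigoplus M_i$ be a finite-dimensional graded representation of $G$, with a $G$-equivariant action of $\fn$ such that $\fn_wM_i\subset M_{i+w}$. Let $\cM=\bigoplus\cM_i$ be the bundle associated with the $G$-module $M$. Let $\cM^\alpha$ be the same smooth bundle with the holomorphic structure $\db+\alpha$. It is filtered by the holomorphic subbundles $\bigoplus_{i\geq k}\cM_i$.

\begin{proposition}\label{prop_natural}
If $F$ is projectively hyperholomorphic, the Dolbeault complex of $\cM^\alpha$ is filtered quasi-isomorphic to $H^\bullet(X,\cM)$ with the differential given by the action of $a$. The spectral sequence of the filtration degenerates at $E_2$.
\end{proposition}

\begin{proof}
Theorem \ref{thm_formal} gives maps of filtered complexes
$$(A^\bullet(\cM),\db+\alpha)\hookleftarrow(Z(\cM),\db+\alpha)\xrightarrow{\ p\ }(H^\bullet(X,\cM),a).$$
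The filtrations are finite. On the associated graded complexes $\alpha$ and $a$ act by zero, so there both maps are quasi-isomorphisms by Lemma \ref{lem_p}. In the last complex the differential raises $i$ by exactly one, so only $d_1$ can be non-zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_jets}]
Take $r=0$ and let $M$ be the quotient of the polynomial algebra on $V$ by the polynomials with no terms of degree at most $k$. Then $\cM^\alpha=J^k\cO_X$ by Lemma \ref{lem_mc}. The dual module gives $\mathcal{D}_X^{\leq k}$. Now apply Proposition \ref{prop_natural}.
\end{proof}

\section{Case of Quantizations}

In this section $X$ is irreducible. A deformation quantization is a flat $\hbar$-adically complete sheaf of $\C[[\hbar]]$-algebras deforming $\cO_X$, locally given by bidifferential operators, whose commutator is $\hbar$ times the Poisson bracket modulo $\hbar^2$.

Equip $W=P[[\hbar]]$ with the fiberwise Moyal product $*$. Throughout this section square brackets of sections of $W$ denote
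\begin{equation}\label{eq_moyal}
[f,g]=\frac{f*g-g*f}{\hbar}=\{f,g\}+\frac{\hbar^2}{24}\,\Pi^{ab}\Pi^{cd}\Pi^{ef}\,\partial_{ace}f\,\partial_{bdf}g+\cdots.
\end{equation}
This equals $\{f,g\}$ when $f$ has degree at most two in $y$. The form $\eta=\sigma_{ab}y^ae^b$ satisfies
$$d^\nabla\eta=0,\qquad[\eta,\cdot]=-\kappa,\qquad\tfrac12[\eta,\eta]=-\sigma.$$
Give $y$ degree one and $\hbar$ degree two. For $\Gamma\in\Omega^1(W)$ with all terms of degree at least three, the connection $d^\nabla+[\eta+\Gamma,\cdot]$ has curvature $-[\theta_\Gamma,\cdot]$, where
\begin{equation}\label{eq_theta}
\theta_\Gamma=\sigma-\rho-(d^\nabla-\kappa)\Gamma-\tfrac12[\Gamma,\Gamma].
\end{equation}
It is called a \emph{Fedosov connection} if $\theta_\Gamma$ does not depend on $y$. We use the following results, with the period normalized to have leading term $[\sigma]$.

\begin{theorem}[{\cite{NT}; see also \cite[Theorem 1.8]{BK}}]\label{thm_nt}
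The flat sections of a Fedosov connection form a deformation quantization of $(X,\sigma)$, whose period is the class of the closed form $\theta_\Gamma$. If $X$ is compact K\"ahler, two quantizations whose periods have the same component in $(H^{2,0}\oplus H^{1,1})[[\hbar]]$ are isomorphic, and in particular have the same period.
\end{theorem}

Fix a series $b=\hbar b^{(1)}+\hbar^2b^{(2)}+\cdots$ of harmonic $(1,1)$-forms. The group $\mathrm{SU}(2)$ acts on harmonic two-forms, and since $h^{2,0}=1$ its only non-trivial summand is spanned by the three K\"ahler forms. So each $b^{(k)}$ is the sum of a $J$-invariant form and a constant multiple of $\omega$. Let $b_1$ be the part of $t(b)$ which is linear in $y$. As in Corollary \ref{cor_alpha}, the form $b_1$ is $\delta$-closed and $t(b)-b_1$ is $\delta$-exact. Moreover $\db b_1=0$, because $\kappa\db b_1=-\db b=0$.

Write $R_{abc}=\partial_{abc}R_3$. The Rozansky--Witten form of the trivalent graph with two vertices joined by three edges is
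$$\Theta=\Pi^{ab}\Pi^{cd}\Pi^{ef}R_{ace}\wedge R_{bdf}.$$
The constant term of $[R,R]$ also contains the graphs with two vertices joined by $5,7,\dots$ edges, and solving Fedosov's equation produces further terms. The next proposition shows that none of them contributes to the period.

\begin{proposition}\label{prop_fedosov}
There is a Fedosov connection with $\theta_\Gamma=\sigma+b-\nu$, where $\nu$ is the series of parallel $(0,2)$-forms in the Dolbeault class of
$$\tfrac12\{b_1,b_1\}+\frac{\hbar^2}{48}\,\Theta.$$
\end{proposition}

\begin{proof}
For $f\in\hbar^2C^\infty(X)[[\hbar]]$ put
$$\Gamma=R+t(b)+\tau(\delta f),\qquad Q=\db\Gamma+\tfrac12[\Gamma,\Gamma],\qquad\nu=Q|_{y=0}.$$
All terms of $\Gamma$ have degree at least three. We have $D\Gamma=-\rho-b$, so \eqref{eq_theta} becomes $\theta_\Gamma=\sigma+b-Q$. Since $b$ is central and $\db$-closed,
$$DQ=[\rho,\Gamma]+\db(\rho+b)-[\rho+b,\Gamma]=0.$$
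Hence $Q=\tau(\nu)$. If $\nu$ is parallel, then $Q=\nu$ and we have a Fedosov connection.

We first compute $p(\nu)$ for an arbitrary $f$. By Proposition \ref{prop_key} and \eqref{eq_taudelta}, the form $\Gamma$ is $\delta$-closed and differs from $b_1+R_3$ by a $\delta$-exact form. The coefficients of the bracket \eqref{eq_moyal} are parallel bundle maps. It follows that
$$\nu=\db\delta f+\tfrac12[\Gamma,\Gamma]\big|_{y=0}$$
is $\delta$-closed, and differs by a $\delta$-exact form from
$$\tfrac12[b_1+R_3,b_1+R_3]\big|_{y=0}=\tfrac12\{b_1,b_1\}+\frac{\hbar^2}{48}\,\Theta.$$
The mixed term is absent because $[b_1,R_3]$ is quadratic in $y$. So $p(\nu)$ is the class in the statement, whatever $f$ is.

It remains to choose $f$ so that $\nu=\sum\hbar^k\nu_k$ is parallel. For $f=0$ we have $\nu_0=\nu_1=0$. Suppose that $k\geq2$ and that $\nu_i$ is parallel for all $i<k$. The coefficients $Q_i=\nu_i$ of $Q$ with $i<k$ are then central. Since $\Gamma\equiv R$ modulo $\hbar$, the coefficient of $\hbar^k$ in the Bianchi identity $\db Q+[\Gamma,Q]=0$ is
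$$\db Q_k+\{R,Q_k\}=0.$$
Setting $y=0$ gives $\db\nu_k=0$. Let $h$ be the harmonic representative of $\nu_k$. It is parallel by Bochner's principle, hence $\delta$-closed. Theorem \ref{thm_ver} gives a function $g$ with $\nu_k=h+\db\delta g$.

Replace $f$ by $f-\hbar^kg$. Modulo $\hbar^{k+1}$ this changes $\nu$ by
$$-\hbar^k\big(\db\delta g+\{R,\tau(\delta g)\}|_{y=0}\big)=-\hbar^k\,\db\delta g.$$
So $\nu_k$ becomes $h$ and the earlier coefficients are unchanged. The corrections converge $\hbar$-adically, which proves the proposition.
\end{proof}

\begin{lemma}\label{lem_square}
The period in Proposition \ref{prop_fedosov} satisfies $q_X(\theta_\Gamma)=8\pi^2r_X\hbar^2$.
\end{lemma}

\begin{proof}
Rescaling $q_X$ rescales $r_X$ by the same factor. We may therefore write $\langle x\rangle=\int_Xx\big/\int_X(\sigma\bs)^n$ and use Beauville's normalization \cite{Bea}:
\begin{equation}\label{eq_q}
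q_X(\lambda\sigma+b+\mu\bs)=\lambda\mu+\frac n2\big\langle b^2(\sigma\bs)^{n-1}\big\rangle.
\end{equation}
Evaluating the Fujiki relations at $x=\sigma+\bs$ gives
$$r_X=\frac{2n-1}{24}\cdot\frac{\binom{2n-2}{n-1}}{\binom{2n}{n}}\big\langle c_2(X)(\sigma\bs)^{n-1}\big\rangle=\frac{n}{48}\big\langle c_2(X)(\sigma\bs)^{n-1}\big\rangle.$$

We shall use the pointwise identity
$$n\,e^a\wedge e^b\wedge\sigma^{n-1}=-\Pi^{ab}\sigma^n.$$
Since $b=e^a\wedge\partial_ab_1$, we have $b^2=-e^a\wedge e^c\wedge\partial_ab_1\wedge\partial_cb_1$. Hence
\begin{equation}\label{eq_bb}
n\,b^2\wedge\sigma^{n-1}=\{b_1,b_1\}\wedge\sigma^n.
\end{equation}
Similarly $\rho=\kappa R_3=\frac12e^a\wedge R_{acd}\,y^cy^d$, so the curvature matrix of $E$ is $\Omega^f{}_d=\Pi^{cf}e^a\wedge R_{acd}$. Therefore
$$\tr\Omega^2=\Pi^{cf}\Pi^{dg}\,e^a\wedge e^b\wedge R_{acd}\wedge R_{bfg},$$
and
\begin{equation}\label{eq_c2}
n\,\tr\Omega^2\wedge\sigma^{n-1}=-\Theta\wedge\sigma^n.
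\end{equation}
As $c_1(X)=0$, the form $\tr\Omega^2$ represents $8\pi^2c_2(X)$.

The class of a $\db$-closed $(0,2)$-form $\xi$ is $\langle\xi\,\sigma^n\bs^{n-1}\rangle\,\bs$. By \eqref{eq_q} and \eqref{eq_bb}, the contributions of $b$ and of $-\frac12\{b_1,b_1\}$ to $q_X(\theta_\Gamma)$ cancel. By \eqref{eq_c2} we are left with
$$q_X(\theta_\Gamma)=-\frac{\hbar^2}{48}\big\langle\Theta\,\sigma^n\bs^{n-1}\big\rangle=8\pi^2\hbar^2\cdot\frac{n}{48}\big\langle c_2(X)(\sigma\bs)^{n-1}\big\rangle=8\pi^2r_X\hbar^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_period}]
The equation in the theorem is $q_X(\theta)=8\pi^2r_X\hbar^2$. So far we have constructed solutions whose $(2,0)$-component is $\sigma$. We obtain the others by rescaling.

Let $\lambda\in1+\hbar\C[[\hbar]]$, and apply Proposition \ref{prop_fedosov} with the parameter $\hbar'=\lambda\hbar$ in place of $\hbar$. The map
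$$\psi(f)(y)=\lambda^{-1}f(\lambda^{1/2}y)$$
takes the bracket \eqref{eq_moyal} for $\hbar'$ to the bracket for $\hbar$. It commutes with $d^\nabla$ and fixes $\rho$. Also $\psi(\eta)-\eta$ has degree at least three. Hence $\psi(\eta+\Gamma)$ defines a Fedosov connection for $\hbar$, with period $\lambda^{-1}\theta_\Gamma$. By Lemma \ref{lem_square},
$$q_X(\lambda^{-1}\theta_\Gamma)=\lambda^{-2}\cdot8\pi^2r_X\hbar'^2=8\pi^2r_X\hbar^2.$$
The component of this period in $(H^{2,0}\oplus H^{1,1})[[\hbar]]$ is $\lambda^{-1}(\sigma+b)$, which is an arbitrary series with leading term $[\sigma]$.

By \eqref{eq_q}, a solution of the equation is determined by this component. So every solution is a period. Conversely, by Theorem \ref{thm_nt}, every quantization has the same period as one of those just constructed.
\end{proof}

\section{The Remaining Case}

For $r=0$, Theorem \ref{thm_vanish} answers Question \ref{question} completely. For Wilson lines we have assumed that $F$ is projectively hyperholomorphic. The following lemma shows where the method needs this.

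\begin{lemma}
Let $N$ be a Hermitian holomorphic bundle. Then $\db$ and $\delta$ anticommute on $A^0(N)$ if and only if $N$ is hyperholomorphic.
\end{lemma}

\begin{proof}
Let $\beta$ be the curvature of $N$. For a section $s$ we have
\begin{align*}
(\delta\db s)(Ju,Jv)&=\nabla^2_{u,Jv}s-\nabla^2_{v,Ju}s,\\
(\db\delta s)(Ju,Jv)&=\nabla^2_{Ju,v}s-\nabla^2_{Jv,u}s.
\end{align*}
The sum is $\big(\beta(u,Jv)-\beta(v,Ju)\big)s$. It vanishes identically if and only if the $(1,1)$-form $\beta$ is $J$-invariant.
\end{proof}

Thus for a general bundle $F$ the operators $\db$ and $\delta$ do not form a double complex on $\End F$, and Lemma \ref{lem_p} is not available. The classes $\chi(c)$ are still defined for such bundles. They are also defined on compact holomorphic symplectic manifolds which are not K\"ahler. We do not know whether the higher classes vanish in these two situations.

\begin{thebibliography}{DGMS75}

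\bibitem[Ban16]{Ban} R.~Bandiera, Formality of Kapranov's brackets in K\"ahler geometry via pre-Lie deformation theory, \emph{Int. Math. Res. Not.} (2016).

\bibitem[Bea83]{Bea} A.~Beauville, Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle, \emph{J. Differential Geom.} 18 (1983), 755--782.

\bibitem[Bec23]{Bec} T.~Beckmann, Derived categories of hyper-K\"ahler manifolds: extended Mukai vector and integral structure, \emph{Compos. Math.} 159 (2023).

\bibitem[BK04]{BK} R.~Bezrukavnikov and D.~Kaledin, Fedosov quantization in algebraic context, \emph{Mosc. Math. J.} 4 (2004), 559--592.

\bibitem[CLL22]{CLL} K.~Chan, N.~C.~Leung and Q.~Li, Kapranov's $L_\infty$ structures, Fedosov's star products, and one-loop exact BV quantizations on K\"ahler manifolds, \emph{Commun. Number Theory Phys.} 16 (2022).

\bibitem[DGMS75]{DGMS} P.~Deligne, P.~Griffiths, J.~Morgan and D.~Sullivan, Real homotopy theory of K\"ahler manifolds, \emph{Invent. Math.} 29 (1975), 245--274.

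\bibitem[Fed94]{Fed} B.~Fedosov, A simple geometrical construction of deformation quantization, \emph{J. Differential Geom.} 40 (1994), 213--238.

\bibitem[HS01]{HS} N.~Hitchin and J.~Sawon, Curvature and characteristic numbers of hyper-K\"ahler manifolds, \emph{Duke Math. J.} 106 (2001), 599--615.

\bibitem[Jia23]{Jia} C.~Jiang, Positivity of Riemann--Roch polynomials and Todd classes of hyperk\"ahler manifolds, \emph{J. Algebraic Geom.} 32 (2023).

\bibitem[Kap99]{Kap} M.~Kapranov, Rozansky--Witten invariants via Atiyah classes, \emph{Compos. Math.} 115 (1999), 71--113.

\bibitem[KL07]{KL} D.~Kaledin and M.~Lehn, Local structure of hyperk\"ahler singularities in O'Grady's examples, \emph{Mosc. Math. J.} 7 (2007), 653--672.

\bibitem[Kon99]{Kon} M.~Kontsevich, Rozansky--Witten invariants via formal geometry, \emph{Compos. Math.} 115 (1999), 115--127.

\bibitem[KW\v{Z}17]{KWZ} A.~Khoroshkin, T.~Willwacher and M.~\v{Z}ivkovi\'c, Differentials on graph complexes, \emph{Adv. Math.} 307 (2017), 1184--1214.

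\bibitem[MO23]{MO} F.~Meazzini and C.~Onorati, Hyper-holomorphic connections on vector bundles on hyper-K\"ahler manifolds, \emph{Math. Z.} 303 (2023).

\bibitem[NT01]{NT} R.~Nest and B.~Tsygan, Deformations of symplectic Lie algebroids, deformations of holomorphic symplectic structures, and index theorems, \emph{Asian J. Math.} 5 (2001), 599--635.

\bibitem[RW97]{RW} L.~Rozansky and E.~Witten, Hyper-K\"ahler geometry and invariants of three-manifolds, \emph{Selecta Math.} 3 (1997), 401--458.

\bibitem[RW10]{RoWi} J.~Roberts and S.~Willerton, On the Rozansky--Witten weight systems, \emph{Algebr. Geom. Topol.} 10 (2010), 1455--1519.

\bibitem[Ver96]{Ver} M.~Verbitsky, Hyperholomorphic bundles over a hyperk\"ahler manifold, \emph{J. Algebraic Geom.} 5 (1996), 633--669.

\bibitem[Zha12]{Zha} Z.~Zhang, A note on formality and singularities of moduli spaces, \emph{Mosc. Math. J.} 12 (2012), 863--879.

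\end{thebibliography}

\end{document}
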